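# The universal property of Deligne's limit categories in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harman identified the ultraproduct limit of the categories $\mathrm{Rep}\,GL_n$ when the limiting field has characteristic zero. We determine the limit for an arbitrary sequence of fields, by an explicit universal property. In characteristic $p$ this gives the universal property anticipated by Etingof, Harman and Ostrik. We deduce Deligne's conjecture that the limit depends only on the $p$-adic limit of the ranks, for general linear, orthogonal and symplectic groups and all primes. For $GL_n$ we also show that each truncation of the limit is attained at finite rank, and we find the exact period in $n$.

## 1. Introduction

A *tensor category* is an essentially small abelian rigid symmetric monoidal category in which $\mathrm{End}(\mathbf 1)$ is a field. A *tensor functor* is an exact linear symmetric monoidal functor. In a tensor category $\otimes$ is exact and $\mathbf 1$ is simple, and tensor functors are faithful [DM].

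Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$, arbitrary fields $k_i$, and integers $n_i\to\infty$. Put $K=\prod_{\mathcal U}k_i$. The ultraproduct of the categories of algebraic representations of $GL_{n_i}$ over $k_i$ contains the object $V=(k_i^{n_i})$. Let $\mathcal C$ be the full subcategory of subquotients of finite sums of objects $V^{\otimes r}\otimes V^{*\otimes s}$. It is a tensor category over $K$.

If $\operatorname{char}K=0$, let $t\in K$ be the class of $(n_i)$. If $\operatorname{char}K=p$, let $t=\lim_{\mathcal U}n_i\in\mathbb Z_p$. In both cases $\binom td$ defines an element of $K$, equal to the class of the sequence $\binom{n_i}{d}$.

### Previous results

*Characteristic zero.* Harman's main theorem [H1] takes $k_i=\overline{\mathbb F}_{p_i}$ with $p_i\to\infty$. It identifies $\mathcal C$ with the abelian envelope of Deligne's category $\underline{\mathrm{Rep}}(GL_t)$, and does the same for symmetric groups. Transcendental $t$ had been treated by Deligne [D2]. The proof uses a theorem of Entova-Aizenbud, Hinich and Serganova [EHS] (see also [C2]): tensor functors out of the envelope correspond to objects of dimension $t$ killed by no Schur functor.

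*Characteristic $p$.* Deligne introduced these limits in a letter to Ostrik, for symmetric, general linear, orthogonal and symplectic groups. He conjectured that they depend only on $t\in\mathbb Z_p$; see [H1, Example 2] and [EHO, §1]. Harman [H2] proved this for symmetric groups. Etingof, Harman and Ostrik [EHO] defined $p$-adic dimensions. They predicted that tensor functors out of $\mathcal C$ correspond to "good" objects of $p$-adic dimension $t$, leaving "good" undefined. Coulembier [C3] showed abstractly that faithful monoidal functors from a rigid category to tensor categories are classified by a possibly infinite family of universal tensor categories.

To my knowledge, both the predicted universal property and Deligne's conjecture for the classical groups have remained open.

### New results

Let $X$ be an object of a tensor category. Write $\Gamma^dX$ and $S^dX$ for the invariants and coinvariants of $\mathfrak S_d$ on $X^{\otimes d}$. Write $\Lambda^dX$ for the **image** of $\mathfrak a_d=\sum_{w}\operatorname{sgn}(w)w$.

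The inclusions $\Lambda^aX\subset\Lambda^{a-1}X\otimes X$ and multiplication in the symmetric algebra give complexes
$$\mathsf K_d(X):\quad 0\to\Lambda^dX\to\Lambda^{d-1}X\otimes S^1X\to\dots\to\Lambda^1X\otimes S^{d-1}X\to S^dX\to0 .$$
Call $X$ **Koszul** if $\mathsf K_d(X)$ and $\mathsf K_d(X^*)$ are exact for all $d\ge1$.

Let $\Sigma_m(X)=\mathrm{Sym}(X^{\oplus m}\oplus X^{*\oplus m})$. Let $q_{ij}:\mathbf 1\to\Sigma_m(X)$ be the coevaluation into the product of the $i$-th copy of $X$ and the $j$-th copy of $X^*$. Say that $X$ has **infinite rank** if $\det_m:=\det(q_{ij})$ is non-nilpotent for every $m$.

**Theorem 1 (universal property).** *Let $\mathcal T$ be a tensor category over an extension field of $K$, of any characteristic. Then $F\mapsto F(V)$ is an equivalence from the groupoid of $K$-linear tensor functors $\mathcal C\to\mathcal T$ to the groupoid of Koszul objects $X\in\mathcal T$ of infinite rank with $\dim\Lambda^dX=\binom td$ for all $d$.*

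In characteristic zero every object is Koszul, and the dimension condition says $\dim X=t$. By the Cauchy formula, $\det_m^j\ne0$ exactly when the Schur functor of shape $(j^m)$ does not kill $X$. So Theorem 1 contains Harman's identification of $\mathcal C$ with the abelian envelope. Our proof does not use [EHS].

**Theorem 2 (Deligne's conjecture).** *Let $\operatorname{char}K=p$, for any prime $p$. Up to tensor equivalence, the pair $(\mathcal C,V)$ depends only on $K$ and $t\in\mathbb Z_p$. The same holds for the limits formed from orthogonal groups or from symplectic groups, with $t$ the $p$-adic limit of the dimensions of the defining representations.*

We may therefore write $\mathrm{Rep}(GL_t)$ for $\mathcal C$ when all $k_i=\mathbb F_p$.

In a large class of categories the hypotheses of Theorem 1 simplify. In characteristic $p$, let $\mathrm{Fr}(Y)$ be the quotient of $\Gamma^pY$ by the image of $\sum_{w\in\mathfrak S_p}w$. Consider the condition

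> **(F)** $\mathrm{Fr}$ is exact, and the natural maps $\mathrm{Fr}(Y)\otimes\mathrm{Fr}(Z)\to\mathrm{Fr}(Y\otimes Z)$ are isomorphisms.

This holds for representations of group schemes, where $\mathrm{Fr}$ is the Frobenius twist, and hence in $\mathcal C$. For $p=2$ the second requirement is automatic [EO]. In that case (F) is just Frobenius exactness, and it holds in every semisimple tensor category.

Recall from [EHO, Theorem 2.3] that there is a unique $\mathrm{Dim}_+X\in\mathbb Z_p$ with $\sum_d\dim(S^dX)z^d=(1-z)^{-\mathrm{Dim}_+X}$.

**Theorem 3.** *Let $\mathcal T$ be a tensor category over an algebraically closed field of characteristic $p$, with objects of finite length, satisfying (F). Then every object of $\mathcal T$ is Koszul. Tensor functors $\mathrm{Rep}(GL_t)\to\mathcal T$ correspond exactly to objects $X$ with $\mathrm{Dim}_+X=t$ and $\Lambda^dX\neq0$ for all $d$.*

Finally, we make the limit effective. For $n\ge r+s$, the dominant weights of $(k^n)^{\otimes r}\otimes(k^n)^{*\otimes s}$ are the weights $(\lambda_1,\lambda_2,\dots,-\mu_2,-\mu_1)$ indexed by
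$$\Pi_{r,s}=\{(\lambda,\mu):\ |\lambda|=r-j,\ |\mu|=s-j\text{ for some }j\ge0\}.$$
The dominance order on $\Pi_{r,s}$ does not depend on $n$. Let $\mathrm{Rep}^{r,s}_n(k)$ be the category of $GL_n$-modules whose composition factors have highest weights in $\Pi_{r,s}$. These are the modules over the rational Schur algebra [DD]. Let $\mathcal C^{r,s}$ consist of the sequences of such modules of bounded length.

**Theorem 4 (sharp periodicity).** *Let $\operatorname{char}K=p$, and let $p^\ell$ be the least power of $p$ exceeding $\min(r,s)$. If $n\ge r+s$ and $n\equiv t\pmod{p^\ell}$, there is an equivalence of highest weight categories $\mathcal C^{r,s}\simeq\mathrm{Rep}^{r,s}_n(K)$ preserving the labels.*

*For every field $k$ of characteristic $p$, the labelled categories $\mathrm{Rep}_n^{r,s}(k)$, $n\geq r+s$, are periodic in $n$ with least period exactly $p^\ell$.*

**Methods and credit.** We first define a functor on tilting objects, then extend it to derived categories, and finally prove that it preserves the hearts. Several ingredients come from elsewhere:

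- Recovering a monoidal highest weight category from complexes of tilting objects is developed in [FG].
- Ringel duality is used to prove periodicity in [H2].
- Our partial trace calculation is a relative of [EHO, Lemma 2.4].
- Splitting off copies of $\mathbf 1$ after base change is Deligne's idea [D1]. Coulembier [C1] related it to Frobenius twists.

## 2. Exterior powers and partial traces

Factor $\mathfrak a_d=\iota\pi$ with $\pi:X^{\otimes d}\twoheadrightarrow\Lambda^dX$ and $\iota:\Lambda^dX\hookrightarrow X^{\otimes d}$. We have
$$\mathfrak a_{a+b}=c\,(\mathfrak a_a\otimes\mathfrak a_b)=(\mathfrak a_a\otimes\mathfrak a_b)\,c',$$
where $c,c'$ are signed sums of coset representatives. Hence there are unique maps
$$m_{a,b}:\Lambda^a\otimes\Lambda^b\to\Lambda^{a+b},\qquad\delta_{a,b}:\Lambda^{a+b}\to\Lambda^a\otimes\Lambda^b$$
with $m(\pi\otimes\pi)=\pi$ and $(\iota\otimes\iota)\delta=\iota$. They are associative and coassociative, and $\delta\pi=(\pi\otimes\pi)c'$.

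For a composition $\alpha$ of $d$, put $\Lambda^\alpha=\bigotimes_i\Lambda^{\alpha_i}$, with maps $\pi_\alpha,\iota_\alpha$. Let $A=(a_{ij})$ be a matrix of nonnegative integers with row sums $\alpha$ and column sums $\beta$. Define $f_A:\Lambda^\alpha\to\Lambda^\beta$ by splitting into the $\Lambda^{a_{ij}}$ using $\delta$, reordering from rows to columns, and merging using $m$. The following basis is well known; see [BEEO].

**Lemma 2.1.** *For $X=k^n$ with $n\ge d$, the $f_A$ form a basis of $\mathrm{Hom}_{GL_n}(\Lambda^\alpha X,\Lambda^\beta X)$. Hence the same holds for $V\in\mathcal C$.*

*Proof.* Both modules are tilting, so the dimension is the same as in characteristic zero, namely the number of matrices $A$. Up to sign, $\iota_\beta f_A\pi_\alpha$ is the sum of $\operatorname{sgn}(w)w$ over the double coset in $\mathfrak S_\beta\backslash\mathfrak S_d/\mathfrak S_\alpha$ indexed by $A$. These operators are linearly independent, because $k\mathfrak S_d$ acts faithfully on $X^{\otimes d}$. ∎

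By duality, the $f_A$ also give bases for the morphisms between the objects $\Lambda^\alpha V\otimes(\Lambda^\beta V)^*$.

**Proposition 2.2.** *Let $X\in\mathcal T$ and $0\le s\le\infty$. Suppose that $\dim\Lambda^cX=\binom tc$ for all $c\le s$. On the full subcategory of objects $\Lambda^\alpha V\otimes(\Lambda^\beta V)^*$ with all $\beta_j\le s$, there is a $K$-linear functor*
$$F:\Lambda^\alpha V\otimes(\Lambda^\beta V)^*\longmapsto\Lambda^\alpha X\otimes(\Lambda^\beta X)^*$$
*which sends the morphism given by $f_A$ to the morphism given by $f_A$. If $s=\infty$, it is symmetric monoidal.*

*Proof.* **Objects without duals.** Call $u\in K\mathfrak S_d$ *admissible* for $(\alpha,\beta)$ if, for both $Y=V$ and $Y=X$, there is a map $u_Y:\Lambda^\alpha Y\to\Lambda^\beta Y$ with $u_Y\pi_\alpha=\pi_\beta u$. Admissibility is preserved by linear combinations, composition and tensor products. The maps $m$, $\delta$ and the symmetries come from admissible elements. By Lemma 2.1, every morphism $\Lambda^\alpha V\to\Lambda^\beta V$ is therefore some $u_V$.

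If $u_V=0$, then $\mathfrak a_\beta u=0$ in $K\mathfrak S_d$, and so $u_X=0$. Thus $u_V\mapsto u_X$ defines a symmetric monoidal functor $F$ on the full subcategory $\mathcal S$ of objects $\Lambda^\alpha V$.

**Partial traces.** We claim that for $c\le s$ and any morphism $f:\Lambda^\alpha\otimes\Lambda^c\to\Lambda^\beta\otimes\Lambda^c$ in $\mathcal S$,
$$F(\operatorname{Tr}_{\Lambda^cV}f)=\operatorname{Tr}_{\Lambda^cX}F(f).$$
Use induction on $c$. We may take $f=f_A$. Let $b$ be the bottom right entry of $A$, and put $a=c-b$. By associativity and coassociativity,
$$f_A=(g\otimes m_{a,b})\circ(1_Y\otimes\sigma\otimes1_{\Lambda^b})\circ(h\otimes\delta_{a,b}).$$
Here $Y$ is the tensor product of the $\Lambda^{a_{ij}}$ outside the last row and column, and $\sigma$ is the symmetry of $\Lambda^a\otimes\Lambda^a$. The maps $h:\Lambda^\alpha\to Y\otimes\Lambda^a$ and $g:Y\otimes\Lambda^a\to\Lambda^\beta$ lie in $\mathcal S$.

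Cyclicity of the trace and the identity $\operatorname{Tr}_{\Lambda^a}((1\otimes\varphi)\sigma)=\varphi$ give
$$\operatorname{Tr}_{\Lambda^c}f_A=g\circ\bigl(1_Y\otimes\operatorname{Tr}_{\Lambda^b}(\delta_{a,b}m_{a,b})\bigr)\circ h,$$
for both $V$ and $X$. If $b<c$, induction applies to the inner trace. If $b=c$, the inner trace is $\dim\Lambda^c$, which is the same for $V$ and $X$. This proves the claim.

**Duals.** Identify morphisms $P\otimes Q^*\to P'\otimes Q'^*$ with morphisms $P\otimes Q'\to P'\otimes Q$. Composition through $P'\otimes Q'^*$ then becomes a composite of the given maps and symmetries, followed by a partial trace over $Q'$. Tensor products and symmetries are expressed by tensor products and symmetries. This is the Int construction of [JSV]. Since $F$ preserves all these operations, it extends as stated. ∎

## 3. The highest weight structure

We use the following standard facts about $GL_n$ over any field [J, Part II, Chapters 4, A, E].

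- $\mathrm{Rep}^{r,s}_n(k)$ is a highest weight category, with standard, costandard and simple objects $\Delta(\nu),\nabla(\nu),L(\nu)$.
- Modules with a good filtration, meaning a filtration by $\nabla$'s, are closed under tensor products and under cokernels of injections.
- $\mathrm{Ext}^1(\nabla(\nu),\nabla(\kappa))\ne0$ implies $\nu>\kappa$.
- For $\nu=(\lambda,\mu)$, the module $T_\nu=\Lambda^{\lambda'}(k^n)\otimes\Lambda^{\mu'}(k^n)^*$ is tilting, with highest weight $\nu$ of multiplicity one. Primes denote transposed partitions.

We also use two facts about a highest weight category with finite poset [R]. Its bounded derived category is the bounded homotopy category of its tilting objects. It is determined by its labelled category of tilting objects (Ringel duality).

**Lemma 3.1.** *The lengths of the standard, costandard and indecomposable projective objects of $\mathrm{Rep}_n^{r,s}(k)$, and of the $T_\nu$, are bounded independently of $k$ and of $n\ge r+s$.*

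*Proof.* By Lemma 2.1, $\dim\mathrm{Hom}(T_\nu,T_\kappa)$ is bounded. The higher Ext groups between these modules vanish. Since $\sum_\kappa(T_\nu:\Delta(\kappa))^2=\dim\mathrm{End}\,T_\nu$, the $\Delta$-filtration of $T_\nu$ has bounded length.

The quotient $T_\nu/\Delta(\nu)$ is filtered by standard modules of lower weight. Induction in each variable therefore bounds $\sum_j\dim\mathrm{Ext}^j(\Delta(\nu),\Delta(\kappa))$.

A projective object surjecting onto $\Delta(\nu)$ is obtained from $\Delta(\nu)$ by successive universal extensions by the $\Delta(\kappa)$, taken in increasing order. So the projective cover $P(\nu)$ has a $\Delta$-filtration of bounded length. The reciprocity $(P(\nu):\Delta(\kappa))=[\nabla(\kappa):L(\nu)]$ now bounds the lengths of the $\nabla$'s. The $\Delta$'s have the same characters, and the remaining bounds follow. ∎

Let $\mathrm{Tilt}\subset\mathcal C$ be the full subcategory of summands of finite sums of objects $\Lambda^\alpha V\otimes(\Lambda^\beta V)^*$.

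**Proposition 3.2.** *Each $\mathcal C^{r,s}$ is a subcategory of $\mathcal C$ and a highest weight category with poset $\Pi_{r,s}$. Its tilting objects are the summands of sums of the $T_\nu$. The functor $K^b(\mathrm{Tilt})\to D^b(\mathcal C)$ is a symmetric monoidal equivalence.*

*Proof.* By Lemma 3.1, the sequences $L(\nu),\Delta(\nu),\nabla(\nu),P(\nu),T_\nu$ lie in $\mathcal C^{r,s}$. By Łoś's theorem they retain their defining properties, their Hom dimensions and their filtrations, which have bounded length. So $\mathcal C^{r,s}$ is a highest weight category with the stated tilting objects. Each of its objects is the cohomology of a complex of tilting objects, and hence lies in $\mathcal C$.

Now $\mathcal C^{r,s}$ contains $V^{\otimes r}\otimes V^{*\otimes s}$, is closed under subquotients, and is contained in $\mathcal C^{r+1,s+1}$. The centre of $GL_n$ separates different values of $r-s$. Thus $\mathcal C$ is an increasing union of finite direct sums of these categories. The last assertion follows by passing to the union. ∎

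## 4. Proof of Theorem 1

Let $E_m(X)$ be the Koszul complex of the $m^2$ elements $q_{ij}$ of the commutative algebra $\Sigma_m(X)$. It is graded by $\mathbb N^m\times\mathbb N^m$. In each multidegree it is a finite complex of finite sums of objects $S^\alpha X\otimes S^\beta X^*$, where $S^\alpha=\bigotimes_i S^{\alpha_i}$.

**Lemma 4.1.** *The complex $E_m(X)$ is exact in positive homological degrees if $X=k^N$ with $N\ge2m$, and also if $X$ has infinite rank.*

*Proof.* For $X=k^N$, the zero locus of the $q_{ij}$ consists of the pairs $k^m\to k^N\to k^m$ with zero composite. The stratum where the first map has rank $\rho\le m$ has dimension
$$\rho(N+m-\rho)+m(N-\rho)=mN+\rho(N-\rho)\le2mN-m^2 .$$
So the $q_{ij}$ form a regular sequence.

Now let $X$ have infinite rank. Put $N=2m$ and $R=\Sigma_N(X)[\det_N^{-1}]$, an algebra in $\mathrm{Ind}\,\mathcal T$. Since $\det_N$ is not nilpotent, $\mathbf 1\to R$ is a monomorphism. Hence $R\otimes-$ is exact and faithful.

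The generators of $\Sigma_N(X)$ give $R$-linear maps $R^N\to R\otimes X\to R^N$ whose composite is the invertible matrix $(q_{ij})$. Therefore $R\otimes X\cong R^N\oplus Y$ for a dualizable $R$-module $Y$. It follows that
$$R\otimes\Sigma_m(X)\cong\Sigma_m(K^N)\otimes_KZ,\qquad Z=\mathrm{Sym}_R(Y^{\oplus m}\oplus Y^{*\oplus m}).$$
Under this isomorphism $q_{ij}$ becomes $q_{ij}\otimes1+1\otimes q'_{ij}$, where $q'_{ij}$ has degree $2$ in $Z$.

Filter $R\otimes E_m(X)$ by the degree in $Z$. The filtration is finite in each multidegree, and the associated graded complex is $E_m(K^N)\otimes_KZ$. This is exact in positive degrees by the first case. ∎

**Necessity.** By Łoś's theorem, $V$ is Koszul, has infinite rank, and satisfies $\dim\Lambda^dV=\binom td$. Tensor functors are exact and faithful, so they preserve these properties.

**Existence.** Let $X$ satisfy the conditions. Proposition 2.2 gives a symmetric monoidal functor $F:\mathrm{Tilt}\to\mathcal T$ with $F(V)=X$. By Proposition 3.2 it induces a triangulated symmetric monoidal functor
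$$\Phi:D^b(\mathcal C)\simeq K^b(\mathrm{Tilt})\to D^b(\mathcal T).$$
Let $\mathcal C_0$ consist of those $M\in\mathcal C$ for which $\Phi(M)$ has cohomology only in degree $0$. It contains $\mathrm{Tilt}$ and is closed under sums and tensor products. The functor $F$ extends to $\mathcal C_0$ as $H^0\Phi$. We must show that $\mathcal C_0=\mathcal C$.

The long exact cohomology sequence and induction on $e$ give the following criterion.

> $(*)$ Let $0\to M_e\to\dots\to M_0\to M\to0$ be exact, with all $M_j\in\mathcal C_0$. If $F(M_\bullet)$ is exact in positive homological degrees, then $M\in\mathcal C_0$ and $F(M)=H_0(F(M_\bullet))$.

*Step 1: $S^dV\in\mathcal C_0$, and $F$ sends $V^{\otimes d}\twoheadrightarrow S^dV$ to $X^{\otimes d}\twoheadrightarrow S^dX$. The same holds for $V^*$ and $X^*$.*

Use induction on $d$. The complex $\mathsf K_d(V)$ resolves $S^dV$ by objects of $\mathcal C_0$. Its terms are quotients of $V^{\otimes d}$, and its differentials are induced by fixed elements of $\mathbb Z\mathfrak S_d$. So $F$ takes this resolution to the corresponding part of $\mathsf K_d(X)$. Since $\mathsf K_d(X)$ is exact, $(*)$ gives the claim.

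The functor $F$ sends the factorization $\mathfrak a_d=\iota\pi$ for $V$ to that for $X$. By duality it does the same for $V^*$ and $X^*$. So the argument also applies to the duals.

*Step 2: every multigraded piece of $H_0(E_m(V))$ lies in $\mathcal C_0$.*

Multiplication of symmetric powers is induced from tensor powers. By Step 1, $F$ therefore takes each multigraded piece of $E_m(V)$ to the same piece of $E_m(X)$. Apply Lemma 4.1 to $V$ and to $X$, and use $(*)$.

*Step 3: $\Phi(\nabla(\lambda,\mu))\in D^{\ge0}$ for all $(\lambda,\mu)$.*

Choose $m$ at least the number of parts of $\lambda$ and of $\mu$. Let $N$ be the piece of $H_0(E_m(V))$ of multidegree $(\lambda,\mu)$.

At finite rank $n\ge2m$, Lemma 4.1 gives a finite resolution of $N$ by modules with good filtrations. So $N$ has a good filtration, and its character is independent of the field. In characteristic zero, the Kashiwara–Vergne decomposition [KV] states that, as a $GL_n\times GL_m\times GL_m$-module,
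$$\Sigma_m(\mathbb C^n)/(q_{ij})\cong\bigoplus_{\kappa,\rho}\nabla(\kappa,\rho)\otimes\mathbb S_\kappa(\mathbb C^m)\otimes\mathbb S_\rho(\mathbb C^m).$$
Here $\kappa,\rho$ range over partitions with at most $m$ parts, and $\mathbb S$ denotes a Schur functor.

Take the weight space $(\lambda,\mu)$ for $GL_m\times GL_m$. We find that $\nabla(\lambda,\mu)$ occurs once in $N$. All the other factors are $\nabla(\kappa,\rho)$ with $(\kappa,\rho)>(\lambda,\mu)$, $|\kappa|=|\lambda|$ and $|\rho|=|\mu|$. By the Ext vanishing recalled in §3, the lowest factor can be placed at the bottom of the filtration.

Passing to $\mathcal C$, we obtain
$$0\to\nabla(\lambda,\mu)\to N\to Q\to0,$$
where $Q$ has a finite filtration by these higher costandard objects. Use descending induction among bipartitions of the given sizes. It gives $\Phi(Q)\in D^{\ge0}$, and Step 2 gives $\Phi(N)\in D^{\ge0}$. The long exact sequence proves the claim.

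*Step 4: $\mathcal C_0=\mathcal C$.*

Consider $0\to L(\nu)\to\nabla(\nu)\to\nabla(\nu)/L(\nu)\to0$. The quotient has composition factors of lower weight. Step 3 and ascending induction give $\Phi(L(\nu))\in D^{\ge0}$. Hence $\Phi(M)\in D^{\ge0}$ for every $M\in\mathcal C$. Since $\Phi$ is monoidal, we also have $\Phi(M)\cong\Phi(M^*)^*\in D^{\le0}$.

Thus $\Phi$ preserves the hearts, and $H^0\Phi:\mathcal C\to\mathcal T$ is a tensor functor sending $V$ to $X$.

**Morphisms.** Let $G,G'$ be tensor functors and let $\varphi:G(V)\to G'(V)$ be an isomorphism. By exactness, $\varphi$ induces isomorphisms $G(\Lambda^\alpha V)\to G'(\Lambda^\alpha V)$ commuting with all the $f_A$. These extend to duals and summands, giving a monoidal isomorphism on $\mathrm{Tilt}$. By Proposition 3.2 it extends to $D^b(\mathcal C)$, and hence to $\mathcal C$. The extension is unique, because every object is a subquotient of a sum of mixed tensor powers of $V$. ∎

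**Remark.** The Koszul condition cannot be dropped. Let $p$ be odd, and let $L$ be the odd line in the category of super objects of $\mathcal C$. Then $X=V\oplus L$ has infinite rank, and $\sum_d\dim(\Lambda^dX)z^d=(1+z)^{t+p-1}$. But $\mathsf K_p(X)$ has the summand $\mathsf K_p(L)$, which has exactly one nonzero term. So $X$ does not come from $\mathrm{Rep}(GL_{t+p-1})$.

## 5. Proof of Theorem 2

Suppose $(\mathcal C,V)$ and $(\mathcal C',V')$ have the same $K$ and $t$. Theorem 1 gives tensor functors in both directions matching $V$ and $V'$. It also shows that their composites are isomorphic to the identities. This proves the general linear case.

Now let $H_i$ be the automorphism group scheme of a nondegenerate alternating form $b$, or a nondegenerate quadratic form $q$, on a space $W_i$ of dimension $N_i\to\infty$. For $p=2$ and odd dimension, nondegenerate means that the associated quadric is smooth. Let $\mathcal D$ be the limit category generated by $W=(W_i)$.

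Two forms of the same type and dimension differ by a torsor. Twisting by it identifies their representation categories and their defining objects. So we may choose the forms freely. We use the following models, built from the defining representation $V$ of $GL_n$.

1. $W=V\oplus V^*$, with its standard alternating form.
2. $W=V\oplus V^*\oplus\mathbf 1^c$ with $c\in\{0,1\}$, and $q(x,\xi,y)=\xi(x)+\sum y_j^2$.
3. For odd $p$, $W=(V\otimes V^*)\oplus\mathbf 1^c$, and $q(x,y)=\operatorname{tr}(x^2)+\sum y_j^2$.

Each model gives homomorphisms $GL_{n_i}\to H_i$, and hence a faithful restriction functor $\mathcal D\to\mathcal C$.

**Lemma 5.1.** *For a fixed model and fixed $c$, the pair $(\mathcal D,W)$ is determined by $(\mathcal C,V)$.*

*Proof.* Over an algebraically closed field, the symplectic group is generated by the transvections $x\mapsto x+b(x,v)v$. The orthogonal group is generated by the reflections $s_v(x)=x-b(x,v)v/q(v)$, where $b$ is the polar form of $q$.

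Let $P$ be a finite sum of mixed tensor powers of $W$, each of total degree at most $e$. The action on $P$ of the transvection, respectively of $q(v)^e$ times the reflection, is a polynomial in $v$ of degree at most $2e$. It therefore defines a morphism
$$\gamma_P:\Bigl(\bigoplus_{j\le2e}\Gamma^jW\Bigr)\otimes P\to P.$$
In each model $q(v)=B(v,v)$ for an evident invariant bilinear form $B$. Thus $\gamma_P$ is the restriction of a fixed combination of contractions and symmetries of $V$ and $V^*$. The formula does not involve $n$ or the field.

Over the algebraic closure, the vectors $(v^{\otimes j})_{j\le2e}$, for $v$ in any dense open set, span $\bigoplus_j\Gamma^jW$. So when $H$ is smooth, a subspace $M\subset P$ is an $H$-submodule exactly when $\gamma_P$ maps $(\bigoplus_j\Gamma^jW)\otimes M$ into $M$. Call such an $M$ *stable*.

The only non-smooth case is $O_N=SO_N\times\mu_2$, for $p=2$ and odd $N$. There we add to the definition of stability that $M$ is preserved by the projection of $P$ onto its summands of odd degree. This accounts for $\mu_2$.

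By Łoś's theorem, the subobjects of $P$ in $\mathcal D$ are exactly its stable subobjects in $\mathcal C$. Hence $\mathcal D$ has the following description in terms of $(\mathcal C,V)$.

- Objects are triples $M_2\subset M_1\subset P$ with $M_1,M_2$ stable.
- Morphisms are those maps $M_1/M_2\to M_1'/M_2'$ in $\mathcal C$ whose graph has stable preimage in $P\oplus P'$.
- The tensor product is $M_1\otimes M_2'+M_2\otimes M_1'\subset M_1\otimes M_1'\subset P\otimes P'$.

Composition and the monoidal constraints are those of $\mathcal C$. ∎

For symplectic groups, model 1 has $\lim n_i=t/2$, and the theorem follows. For orthogonal groups, model 2 shows that $\mathcal D$ depends only on $K$, on $t$, and on the parity of $\mathcal U$-almost all $N_i$. If $p=2$, this parity is determined by $t$.

If $p$ is odd, choose $c\ge0$ with $t-c\equiv1\pmod p$. By Hensel's lemma, $t-c=u^2$ for some $u\in\mathbb Z_p$. Choose two sequences $n_i\to\infty$ converging $p$-adically to $u$, one consisting of even integers and one of odd integers. They give equivalent pairs $(\mathcal C,V)$. By Lemma 5.1, model 3 gives equivalent pairs $(\mathcal D,W)$. The two sequences of dimensions $n_i^2+c$ both converge to $t$ and have opposite parities. So the parity does not matter. ∎

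## 6. Proof of Theorem 3

Assume (F). Let $Q_dY$ be the quotient of $\Gamma^dY$ by the images of the transfers $(Y^{\otimes d})^H\to\Gamma^dY$ from all intransitive subgroups $H\subset\mathfrak S_d$. It suffices to use the subgroups $\mathfrak S_a\times\mathfrak S_{d-a}$ with $0<a<d$.

The natural map $\Gamma^dY\otimes\Gamma^dZ\to\Gamma^d(Y\otimes Z)$ descends to $Q_d$. We have $Q_p=\mathrm{Fr}$, since intransitive subgroups of $\mathfrak S_p$ have order prime to $p$. If $d$ is not a power of $p$, some $\binom da$ with $0<a<d$ is prime to $p$, and so $Q_d=0$.

**Lemma 6.1.** *For $d=p^j$, there is an isomorphism $Q_d\cong\mathrm{Fr}^j$ compatible with the maps for tensor products. In particular, $Q_d$ is exact and monoidal. Moreover, the natural map $Q_dY\to S^dY$ is a monomorphism.*

*Proof.* The map to $S^dY$ exists because intransitive subgroups have index divisible by $p$. Once $Q_d$ is known to be monoidal, the pairing $Q_dY\otimes Q_d(Y^*)\to\mathbf 1$ is perfect. This implies that $Q_dY\to S^dY=(\Gamma^d(Y^*))^*$ is a monomorphism. So it suffices to prove the first statement.

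Use induction on $j$, the cases $j\le1$ being clear. Write $d=pe$, $G=\mathfrak S_e\wr\mathfrak S_p$ and $M=Y^{\otimes d}$. The index of $G$ in $\mathfrak S_d$ is prime to $p$. Hence every subgroup of $G$ of index prime to $p$ contains a Sylow subgroup of $\mathfrak S_d$, and so contains a $d$-cycle.

By induction and (F), the map $M^G\to M_G$ factors as
$$\Gamma^p\Gamma^eY\twoheadrightarrow\mathrm{Fr}(\Gamma^eY)\twoheadrightarrow\mathrm{Fr}(Q_eY)\hookrightarrow\mathrm{Fr}(S^eY)\hookrightarrow S^pS^eY .$$
Let $J$ be its kernel, so that $M^G/J=\mathrm{Fr}(Q_eY)$.

The kernel $J$ contains all transfers from subgroups of index divisible by $p$, and in particular from all intransitive subgroups. Conversely, by exactness of $\mathrm{Fr}$, it is generated by transfers from $\mathfrak S_e^p$ and from the groups $H\wr\mathfrak S_p$ with $H\subset\mathfrak S_e$ intransitive. These groups are intransitive. So $J$ is exactly the sum of the transfers from intransitive subgroups of $G$.

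By the Mackey formula, restriction and transfer induce maps between $Q_dY$ and $M^G/J$. The composite $\mathrm{tr}\circ\mathrm{res}$ is the unit $[\mathfrak S_d:G]$. The composite $\mathrm{res}\circ\mathrm{tr}$ is the identity plus transfers from groups $G\cap gGg^{-1}$ with $g\notin G$.

A $d$-cycle preserves only one partition into $p$ blocks of size $e$. So these intersections contain no $d$-cycle, and their index in $G$ is divisible by $p$. The extra terms therefore vanish modulo $J$. Thus restriction is an isomorphism $Q_dY\to\mathrm{Fr}(Q_eY)$, and it respects the maps for tensor products. ∎

**Every object is Koszul.** For an object $M$ with an $\mathfrak S_d$-action, form the complex with terms $(\mathfrak a_aM)_{\mathfrak S_{d-a}}$ and differentials induced by the inclusions $\mathfrak a_aM\subset\mathfrak a_{a-1}M$. For $M=X^{\otimes d}$ this is $\mathsf K_d(X)$.

Let $h(M)$ be its total homology. The functor $h$ is additive. If $U$ has trivial action, then $h(U\otimes M)=U\otimes h(M)$ and $h(U)=0$.

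We show by induction on $d\geq1$ that $h(X^{\otimes d})=0$. The part of bidegree $(a,d-a)$ in $\mathsf K_d(X\oplus X)$ is $\mathsf K_a(X)\otimes\mathsf K_{d-a}(X)$. The inductive hypothesis therefore gives
$$h\bigl(\mathrm{Ind}_{\mathfrak S_a\times\mathfrak S_{d-a}}^{\mathfrak S_d}X^{\otimes d}\bigr)=0\qquad(0<a<d).$$

Evaluation gives an equivariant map $\Gamma^d(X\otimes X^*)\otimes X^{\otimes d}\to X^{\otimes d}$, and hence a map
$$\rho:\Gamma^d(X\otimes X^*)\otimes h(X^{\otimes d})\to h(X^{\otimes d}).$$

First, $\rho$ vanishes on transfers from $\mathfrak S_a\times\mathfrak S_{d-a}$. Indeed, let $U$ be the invariants of this subgroup in $(X\otimes X^*)^{\otimes d}$, given the trivial $\mathfrak S_d$-action. The resulting map $U\otimes X^{\otimes d}\to X^{\otimes d}$ is a relative trace $\sum_g g\varphi g^{-1}$. It therefore factors through $U\otimes\mathrm{Ind}\,X^{\otimes d}$, which $h$ kills.

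Second, $\rho$ vanishes on the image of $\Gamma^dX\otimes\Gamma^d(X^*)$. There the evaluation map factors through $\Gamma^dX$, which has trivial action.

By Lemma 6.1, or because $Q_d=0$, these subobjects together span $\Gamma^d(X\otimes X^*)$. So $\rho=0$. But the restriction of $\rho$ along $\mathrm{coev}^{\otimes d}$ is the identity of $h(X^{\otimes d})$. Hence $h(X^{\otimes d})=0$.

**Infinite rank.** The element $\det_m:\mathbf 1\to U:=X^{\otimes m}\otimes X^{*\otimes m}$ corresponds under duality to $\mathfrak a_m$. So it is nonzero exactly when $\Lambda^mX\ne0$, and it is then a monomorphism. For $d=p^j$, its $d$-th power is the composite
$$\mathbf 1\xrightarrow{Q_d(\det_m)}Q_dU\cong(Q_dX)^{\otimes m}\otimes(Q_dX^*)^{\otimes m}\hookrightarrow(S^dX)^{\otimes m}\otimes(S^dX^*)^{\otimes m}.$$
By Lemma 6.1 this is again a monomorphism. Thus $X$ has infinite rank if and only if all its exterior powers are nonzero.

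**Dimensions.** Exactness of the $\mathsf K_d(X)$ gives $\sum_d\dim(\Lambda^dX)z^d=(1+z)^{\mathrm{Dim}_+X}$. Theorem 3 now follows from Theorem 1. ∎

## 7. Proof of Theorem 4

By duality we may assume $s\le r$. Since $s<p^\ell$, Lucas's theorem gives $\binom nc=\binom tc$ in $K$ for $c\le s$. Apply Proposition 2.2 to $X=K^n\in\mathrm{Rep}\,GL_n$. We obtain a functor sending $T_\nu$ to $T_\nu$ for every $\nu\in\Pi_{r,s}$.

Morphisms between these objects correspond to morphisms between products of exterior powers of total degree at most $r+s\le n$. By Lemma 2.1 the functor takes bases to bases. It therefore induces an equivalence between the tilting categories of $\mathcal C^{r,s}$ and $\mathrm{Rep}_n^{r,s}(K)$.

This equivalence preserves labels. Indeed, the indecomposable tilting object of weight $\nu$ is the unique indecomposable summand of $T_\nu$ occurring in no $T_\kappa$ with $\kappa<\nu$. Ringel duality now gives the first assertion. Taking $K=\mathbb F_p$ and extending scalars shows that $p^\ell$ is a period over every field of characteristic $p$.

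For sharpness we may assume $s\ge1$. Put $b=p^{\ell-1}\le s$ and $a=r-s$. By Pieri's rule, the tilting module
$$T=\Lambda^{a+b}(k^n)\otimes\Lambda^b(k^n)^*$$
has the standard factors $\Delta(1^{a+j},1^j)$ for $0\le j\le b$, each once. So a label-preserving equivalence between two ranks preserves $T$. It also preserves the simple module $\Lambda^a(k^n)$.

By Lemma 2.1, the spaces of maps $\Lambda^a\to T$ and $T\to\Lambda^a$ are one-dimensional. The composite of their generators is
$$\operatorname{Tr}_{\Lambda^b}(\delta_{a,b}m_{a,b})=\binom{n-a}{b}\,\mathrm{id}.$$
To see this, note that the diagonal coefficient of $\delta m$ at a standard basis vector $e_I\otimes e_J$ is $1$ if $I\cap J=\emptyset$, and $0$ otherwise.

Hence $\Lambda^a$ is a summand of $T$ exactly when the digit of $n-a$ at $p^{\ell-1}$ is nonzero. This condition does not have period $p^{\ell-1}$. The least period divides $p^\ell$, so it equals $p^\ell$. ∎
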